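\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\Th}{\Theta}
\newcommand{\La}{\Lambda}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Tilting in the H\'enon family]{Tilting in the H\'enon family:\\
a disconnected connectedness locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
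We study the set $\MM\subset\C^2$ of parameters $(c,b)$ for which the H\'enon
map $(x,y)\mapsto(x^2+c-by,x)$ has a connected Julia set. It is shown that,
unlike the Mandelbrot set, $\MM$ is disconnected, as conjectured by Ishii. In
fact, $\MM$ has infinitely many components that stay away from the line $b=0$,
and it is not locally connected. It is also shown that every slice of $\MM$ with
small non-zero Jacobian $b$ is disconnected, with a number of components that
tends to infinity as $b\to0$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The study of the parameter plane of the polynomials $x^2+c$ rests on the theorem
of Douady and Hubbard \cite{DH} that the Mandelbrot set is connected. The
two-dimensional counterpart of this family consists of the H\'enon maps
$$
  F=F_{c,b}\colon (x,y)\mapsto (x^2+c-by,\ x),\qquad (c,b)\in\C^2 .
$$
The counterpart of the Mandelbrot set is the {\it connectedness locus}
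$$
  \MM=\{(c,b)\in\C^2:\ \text{the Julia set $J$ of $F_{c,b}$ is connected}\},
$$
where for $b=0$ one takes the Julia set of $x^2+c$.

Bedford and Smillie \cite{BS} characterized $\MM$ dynamically: a dissipative map
belongs to it exactly when no critical point on its unstable manifolds escapes to
infinity. Hyperbolic parameters of the Mandelbrot set persist in $\MM$ for small
$b$ (see \cite{FS,HO}), and parabolic ones continue to curves in $\MM$
\cite{RT}. Much less is known about the global shape of $\MM$. In his section on
parameter loci in the problem list \cite{H}, Ishii conjectured that $\MM$ is
disconnected. The evidence reported there, due to Arai and Ishii, is that
$\MM\cap\R^2$ is disconnected. This leaves open the possibility that the real
pieces are joined through complex parameters.

\medskip
In this paper we prove the conjecture, in a stronger form (Theorem~\ref{islands}):

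\smallskip\noindent
{\it The locus $\MM$ has infinitely many connected components that are disjoint
from the line $b=0$. They accumulate at the Chebyshev parameter $(-2,0)$, and
$\MM$ is not locally connected at this point.}

\smallskip\noindent
Thus, there are H\'enon maps with connected Julia set and arbitrarily small
Jacobian that cannot be deformed to a polynomial without disconnecting the Julia
set. We also show that the Douady--Hubbard theorem fails as soon as the Jacobian
is turned on (Theorem~\ref{slices}):

\smallskip\noindent
{\it For every sufficiently small complex $b\ne0$, the slice
$\MM_b=\{c:(c,b)\in\MM\}$ has at least $\frac1{20}\log(1/|b|)$ connected
components.}

\smallskip\noindent
The proofs do not use a computer.

\medskip
The idea is partly inspired by the work of de Carvalho, Lyubich and Martens \cite{CLM} on
H\'enon renormalization. They found that a long return of a dissipative map is
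one-dimensional up to a {\it tilt} whose size is the Jacobian of the return. The
tilt is minute, but it is never zero, and it governs the geometry at the scale
where it matches a one-dimensional scaling factor. In \cite{CLM} this matching
destroys rigidity and bounded geometry of the period-doubling Cantor set. We do
not need the renormalization operator itself, but a similar matching appears twice.

First, we match $b$ with $4^{-n}$, the contraction of $n$ backward steps near
the fixed point $2$ of $x^2-2$. At this scale the tilt splits the critical value
in two, and the two values can be moved independently by $c$ and $b$. We send
both of them into a trap, along routes of different lengths. This produces a
connected Julia set (\S\ref{connected sec}).

Second, we match the tilt of a very long return, of order $b^{n^2}$, with a power
of the multiplier at the other fixed point, $-1$. In dimension one, a critical
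orbit may land on this point without harm to connectivity. In dimension two the
critical value has companions, displaced from it by the tilt. We exhibit three
companions whose displacements cannot all be nearly real (\S\ref{tilt sec}).
Since the Julia set of $x^2-2$ is a real segment, one of them escapes. This
yields real hypersurfaces in the parameter space that miss $\MM$
(\S\ref{walls sec}), and we use them to wall in the parameters found in the first
step.

\begin{rem}
The closest earlier use of the tilt is due to Yampolsky and Yang \cite{YY}, who
showed that strongly dissipative golden-mean semi-Siegel H\'enon maps have
disconnected Julia sets for a dense set of Jacobians. Compare also the dense set
of heteroclinic tangencies in \cite{LM}. Density is not enough to separate $\MM$:
we need to exclude {\it every} parameter on a closed hypersurface. The picture of
a Cantor set of critical points labeled by their pasts goes back to Benedicks
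and Carleson \cite{BC}, and the rescaling of parameters near a Misiurewicz point
to Tan Lei \cite{T}. Constructing orbits from a sequence of square roots is a
standard device, see e.g.\ \cite{SM}.
\end{rem}

\section{General notation and terminology}

Let $\D_r=\{|z|<r\}$, $\D=\D_1$, and let $T(x)=x^2-2$ be the Chebyshev map, so
that $T(2\cos\theta)=2\cos2\theta$.

An {\it orbit} of $F$ will be written as a sequence $(x_j)$, where
$F(x_j,x_{j-1})=(x_{j+1},x_j)$. Thus,
\begin{equation}\label{orbit}
  x_{j+1}=x_j^2+c-b\,x_{j-1}.
\end{equation}
The difference $\de_j=x_j-x_j'$ of two orbits satisfies
\begin{equation}\label{difference}
  \de_{j+1}=S_j\,\de_j-b\,\de_{j-1},\qquad S_j=x_j+x_j' .
\end{equation}
The iterates $(u_j,u_{j-1})$ of a tangent vector satisfy the same equation with
$S_j=2x_j$.

We always have $|c+2|\le 1/10$ and $|b|\le1/10$. If $|x_j|>3$ and
$|x_j|\ge|x_{j-1}|$ then $|x_{j+1}|>2|x_j|$, and the orbit {\it escapes}.
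For $b\neq0$ the same holds with time reversed. Hence, if an orbit is bounded in
the past, then
\begin{equation}\label{filtration}
  |x_j|\le3\ \Longrightarrow\ |x_i|\le3\ \text{ for all } i\le j .
\end{equation}

The Julia set is $J=\partial K^+\cap\partial K^-$, where $K^\pm$ is the set of
points with bounded forward, respectively backward, orbit. The Green function
$G^+=\lim2^{-j}\log^+|x_j|$ is positive and pluriharmonic outside $K^+$. On the
region $\{|x|>3,\ |x|\geq |y|\}$ it differs from $\log|x|$ by a quantity that is
bounded uniformly in the parameters. It follows that
\begin{equation}\label{green}
  G^+(x,y)\to G(x)\quad\text{as}\quad (c,b)\to(-2,0),
\end{equation}
locally uniformly on $(\C\smallsetminus[-2,2])\times\C$, where $G$ is the Green
function of $[-2,2]$.

We will rely on the following criterion.

\begin{thm}[Bedford--Smillie \cite{BS}]\label{criterion}
Let $0<|b|<1$.
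\begin{enumerate}
\item[\rm(1)] If $J$ is connected then, for every saddle $p$, the restriction of
$G^+$ to $W^u(p)\smallsetminus K^+$ has no critical points.
\item[\rm(2)] If $J$ is disconnected then the restriction of $G^+$ to some Pesin
unstable manifold of the measure of maximal entropy has a critical point outside
$K^+$. In particular, there are a point $z\in K^-\smallsetminus K^+$ and a vector
$e\ne0$ at $z$ such that $DF^{-j}e\to0$ as $j\to+\infty$ and $\partial G^+(e)=0$.
\end{enumerate}
\end{thm}

For a large integer $n$, we rescale the parameters as follows:
\begin{equation}\label{scaling}
  c=-2+4^{-n}s,\qquad b=4^{-n}t .
\end{equation}
The point $(s,t)$ ranges over the bidisk
$$
  \PP=\{|s-s_0|<\eps,\ |t|<\eps\},\qquad s_0=3\pi^2/8,\quad \eps=10^{-3}.
$$
We let $\MM^n\subset\PP$ be the set of those $(s,t)$ for which $(c,b)\in\MM$.
It will be convenient to use the linear coordinates
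\begin{equation}\label{Theta}
  \Th^\pm=\tfrac23\,s-\left(\tfrac1{12}\pm\sqrt2\right)t .
\end{equation}
Both equal $\pi^2/4$ at the center of $\PP$, and $\Th^--\Th^+=2\sqrt2\,t$.

The map $F$ has a fixed point $(\beta,\beta)$ with
\begin{equation}\label{beta}
  \beta=2+4^{-n}(2t-s)/3+O(16^{-n}).
\end{equation}
For $b\ne0$ it is a saddle, whose unstable manifold is denoted by $W^u(\beta)$.

All statements are made for $n$ sufficiently large. The symbols $O(\cdot)$ and
$o(\cdot)$ refer to $n\to\infty$ and are uniform over $\PP$.

\section{Orbits near the Chebyshev map}

In this section we follow the orbits that start near the fold $x=0$. We then
construct eight disks in $W^u(\beta)$ that cross the fold, and attach a critical
value to each of them.

\subsection{The passage near $\beta$}
For $\Th\in\C$, consider the model sequence
$$
  x_1^*(\Th)=-2,\qquad x_j^*(\Th)=2\cos\big(2^{\,j-n-1}\sqrt\Th\big),\quad j\ge2 .
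$$
From time $2$ on it is an orbit of $T$, and $x^*_{n+1}=2\cos\sqrt\Th$.

\begin{lem}\label{passage}
Let $|x_0|\le2^{-n}$ and $x_1=-2+4^{-n}(\Th+s/3+t/12)$, where $|\Th|\le4$. Then
$$
  x_j=x_j^*(\Th)+O(2^{-n}),\qquad 1\le j\le n+1 .
$$
For any fixed $k$, the same holds for $j\le n+1+k$, with a constant depending
on $k$.
\end{lem}

\begin{proof}
Let $\de_j=x_j-\beta$ and $\de_j^*=x_j^*-2$. Then $\de_j^*=O(4^{j-n})$ for
$2\le j\le n+1$. By (\ref{orbit}) and (\ref{beta}),
$$
  \de_2=-4^{-n}(4\Th+t)+O(8^{-n}).
$$
Since $\de_1=-4+O(4^{-n})$, equation (\ref{difference}) gives
$\de_3=-4^{2-n}\Th+O(8^{-n})$. So the error $e_j=\de_j-\de_j^*$ satisfies
$e_3=O(8^{-n})$, and for $j\ge3$,
$$
  e_{j+1}=(4+\de_j+\de_j^*)\,e_j+(2\beta-4)\,\de_j-b\,\de_{j-1}.
$$
Assume that $|e_i|\le4^{i-n}$ for $3\le i\le j\le n$. Then $\de_i=O(4^{i-n})$ for
$2\le i\le j$, and
$$
  |e_{i+1}|\le4\big(1+O(4^{i-n})\big)|e_i|+O(4^{i-2n}),\qquad 3\le i\le j.
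$$
It follows that $4^{n-j-1}|e_{j+1}|=O(2^{-n}+n4^{-n})$, which closes the induction
and proves the first assertion. The second one follows, since $F$ is within
$O(4^{-n})$ of the map $(T(x),x)$ on bounded sets.
\end{proof}

\subsection{Orbits with prescribed itinerary}

\begin{lem}\label{itinerary}
Let $I=\{1,2,\dots\}$ or $I=\{-1,-2,\dots\}$, and let $a_j$ and
$0<r_j\le|a_j|/20$ be given for $j\in I$. Assume that, for the values of
$(x_0,c,b)$ under consideration,
\begin{equation}\label{hypothesis}
  |x_{j+1}+b\,x_{j-1}-c-a_j^2|\le\tfrac74\,|a_j|\,r_j,\qquad j\in I,
\end{equation}
whenever $|x_i-a_i|\le r_i$ for all $i\in I$. Then there is a unique sequence with
$|x_j-a_j|\le 0.9\,r_j$ that satisfies {\rm(\ref{orbit})} for all $j\in I$. It
depends holomorphically on $(x_0,c,b)$.
\end{lem}

\begin{proof}
Replace each $x_j$ with the square root $x_j'$ of $x_{j+1}+bx_{j-1}-c$ which is
nearest to $a_j$. Then $|x_j'+a_j|\ge1.95\,|a_j|$, so $|x_j'-a_j|\le0.9\,r_j$. In
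the coordinates $(x_j-a_j)/r_j$, we obtain a holomorphic map from the unit ball of
$\ell^\infty$ into the ball of radius $0.9$. By the Earle--Hamilton Theorem
\cite{EH}, its iterates converge to a unique fixed point. Being a bounded limit
of holomorphic functions of $(x_0,c,b)$, the fixed point is holomorphic.
\end{proof}

\subsection{Unstable disks}\label{disks}
Let $m=n^2$ and $c_0=-2+4^{-n}s_0$. We will use backward orbits of $0$ under
$x^2+c_0$:
$$
  a_0=0,\qquad a_{-j}^2=a_{-j+1}-c_0 .
$$
Choose a {\it class} $\si\in\{+,-\}$. Let $a_{-1}$ have the sign $\si$, and let
$a_{-2},\dots,a_{-m}$ be positive. These numbers converge geometrically to the
fixed point $\beta_0=2-4^{-n}s_0/3+O(16^{-n})$ of $x^2+c_0$, so
$a_{-m}=\beta_0+o(4^{-n})$. If we now take the negative root, then
$a_{-m-1}=-\beta_0+o(4^{-n})$, and
$$
  a_{-m-2}^2=-\beta_0-c_0+o(4^{-n})=-\big(\pi^2/4+o(1)\big)\,4^{-n}.
$$
Hence $a_{-m-2}=\pm a$, where
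\begin{equation}\label{a}
  a=i\,\big(\pi/2+o(1)\big)\,2^{-n}\quad\text{is purely imaginary.}
\end{equation}
We single out four {\it pasts} in each class, labeled by $l=0,1,2,3$:
$$
\begin{array}{c|ccc}
 l & a_{-m-1} & a_{-m-2} & a_{-m-3}\\ \hline
 0 & \approx-2 & a & \approx\sqrt2\\
 1 & \approx 2 & \approx 2 & \approx 2\\
 2 & \approx-2 & -a & \approx\sqrt2\\
 3 & \approx-2 & a & \approx-\sqrt2
\end{array}
$$
At all earlier times we take the root with positive real part. So the past
$l\ge1$ departs from the past $0$ at time $-m-l$. Apart from $\pm a$, all the
numbers $a_{-j}$, $j\geq1$, have modulus between $0.76$ and $2.1$; note that
$\sqrt{2-\sqrt2}=0.765\dots$

Let
$$
  r_{-j}=(4/5)^j\,2^{-n}+40\,\eps\,4^{-n},
$$
except that for $l\ne1$ and $j\ge m+2$ we let $r_{-j}=20\,\eps\,2^{-n}$.

\begin{lem}\label{unstable}
For each class $\si$, each past $l$, and each $\chi\in\D$, there is a backward
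orbit with $x_0=2^{-n}\chi$ and $|x_{-j}-a_{-j}|\le r_{-j}$ for $j\ge1$. The
function $Y_l^\si(\chi)=x_{-1}$ is holomorphic in $(\chi,s,t)$, and
$$
  Y_l^\si=\si\sqrt2+O(2^{-n}).
$$
If $b\ne0$, the disk $\chi\mapsto(2^{-n}\chi,\,Y^\si_l(\chi))$ lies in
$W^u(\beta)$.
\end{lem}

\begin{proof}
Put $r_0=2^{-n}$. At time $-j$, the left-hand side of (\ref{hypothesis}) is at most
$$
  r_{-j+1}+3|b|+|c-c_0|\le r_{-j+1}+4\,\eps\,4^{-n}.
$$
If $|a_{-j}|\ge0.76$, this is less than $1.33\,r_{-j}$, as required. At the
exceptional time $-m-2$, it is at most $45\,\eps\,4^{-n}$, while the right-hand side
exceeds $54\,\eps\,4^{-n}$. So Lemma~\ref{itinerary} applies.

For large $j$, the point $x_{-j}$ is close to $2$. By (\ref{difference}), the
differences $\de_j=x_j-\beta$ satisfy
$$
  \limsup_{j\to-\infty}|\de_j|\le\frac{1+|b|}{3}\,\limsup_{j\to-\infty}|\de_j| .
$$
Hence they tend to $0$.
\end{proof}

Along these disks,
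\begin{equation}\label{first step}
  x_1=-2+4^{-n}\big(\chi^2+s-t\,Y_l^\si(\chi)\big).
\end{equation}
Thus, Lemma~\ref{passage} applies with $\Th=\Th^\si+\chi^2+O(2^{-n})$.

\subsection{Fold values}
A number $A\in(2,3)$ is called {\it marked} if $T^k(2\cos\sqrt A)=-1$ for some
$k\ge1$. Marked numbers are dense in $(2,3)$. For a marked $A$, the sequence
$x_j^*(A)$ is real and equals $-1$ for $j\ge n+1+k$. It is bounded away from $0$
uniformly in $n$, since the $T$-orbit of $0$ does not contain $-1$. In what
follows, constants may depend on $A$.

\begin{lem}\label{stable}
Let $A$ be marked. There is a holomorphic function
$U(\chi,s,t)=A+s/3+t/12+O(2^{-n})$ on $\D\times\PP$ such that the orbit with
$\bar x_0=2^{-n}\chi$ and $\bar x_1=-2+4^{-n}U$ satisfies
$$
  \bar x_j=x_j^*(A)+O(2^{-n})\qquad\text{for all } j\ge1 .
$$
\end{lem}

\begin{proof}
Apply Lemma~\ref{itinerary} with $a_j=-1$, $r_j=10\cdot4^{-n}$ and $x_0\in\D_3$.
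It gives a holomorphic function $h=-1+O(4^{-n})$ on $\D_3$ such that the forward
orbit with $x_1=h(x_0)$ stays within $O(4^{-n})$ of $-1$ from time $1$ on.

For the orbit of Lemma~\ref{passage}, with $\Th$ near $A$, we have
$$
  x_{n+1+k}-h(x_{n+k})=T^k(2\cos\sqrt\Th)+1+O(2^{-n}).
$$
The main term has a simple zero at $\Th=A$. By Rouch\'e's Theorem, the left-hand
side has a unique zero nearby. This zero is $A+O(2^{-n})$ and is holomorphic in
$(\chi,s,t)$.
\end{proof}

Let us compare the unstable disks with this family of bounded orbits. By
(\ref{first step}) and (\ref{Theta}),
\begin{equation}\label{Delta}
  \Delta_l(\chi):=4^n(x_1-\bar x_1)=\chi^2+s-t\,Y_l^\si(\chi)-U
  =\chi^2+\Th^\si-A+O(2^{-n}).
\end{equation}
So $\Delta_l$ has a unique critical point in $\D_{1/2}$, which is non-degenerate and
close to $0$. We call the corresponding critical value the {\it fold value}, and
denote it by $\zeta_l=\zeta^\si_l(A)$. It is a holomorphic function on $\PP$, and
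\begin{equation}\label{zeta}
  \zeta^\si_l(A)=\Th^\si-A+O(2^{-n}).
\end{equation}

\section{The tilt}\label{tilt sec}

The four fold values of a given class are indistinguishable in the approximation
(\ref{zeta}). In this section we compute their mutual displacements. Each of them
is of the order of the contraction accumulated since the two pasts came together.
Our interest is in their arguments.

\begin{prop}\label{tilt}
Fix a class $\si$ and a marked number $A$, and let $|b|\ge32^{-n}$. Then the
displacements $d_l=\zeta_l-\zeta_0$, $l=1,2,3$, satisfy
$$
  \exp(-Cn^3)\le|d_l|=o(1),
$$
and the argument of $d_2^2/(d_1d_3)$ is within $1/10$ of $\pm\pi/2$.
\end{prop}

\begin{proof}
Fix $\chi\in\D$. Let $\de_j$ be the difference between the backward orbits with
the pasts $l$ and $0$, and let $S_j$ be their sum. Since $\de_0=0$, equation
(\ref{difference}) gives
$$
  \de_{-j}=p_j\,\de_{-j-1},\qquad\text{where}\quad
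  p_0=0,\quad p_j=\frac{b}{S_{-j}-p_{j-1}},
$$
as long as the denominators do not vanish. For $j\le m$ we have
$S_{-j}=2a_{-j}+O(2^{-n})$, with the same $a_{-j}$ for all four pasts. By induction,
$|p_j|\le|b|$ and $p_j=(1+O(2^{-n}))\,b/(2a_{-j})$. Since $m2^{-n}\to0$,
$$
  Y_l-Y_0=\de_{-1}=(1+o(1))\,P\,\de_{-m-1},\qquad
  P=\prod_{j=1}^m\frac{b}{2a_{-j}} .
$$

Let us compute $\de_{-m-1}$. We write $u\simeq v$ if $|u/v-1|\le1/50$. Note that
$r_{-m-2}<0.013\,|a|$ for $l\ne1$.

For $l=1$, we have $\de_{-m-1}=4+o(1)$.

For $l=2$ and $l=3$, we have $S_{-m-1}=-4+o(1)$, so $p_{m+1}=-(1+o(1))\,b/4$.

For $l=2$, the difference $\de_{-m-2}$ equals $-2a$ up to a relative error of
$0.013$.

For $l=3$, the sum $S_{-m-2}$ equals $2a$ up to the same relative error, while
$p_{m+1}=o(a)$. So $p_{m+2}$ equals $b/(2a)$ up to a relative error of $0.014$.
Moreover, $\de_{-m-3}=-2\sqrt2+o(1)$.

Altogether, uniformly in $\chi$,
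\begin{equation}\label{three}
  Y_1-Y_0\simeq4P,\qquad Y_2-Y_0\simeq\frac{ab}{2}\,P,\qquad
  Y_3-Y_0\simeq\frac{\sqrt2\,b^2}{4a}\,P .
\end{equation}

By (\ref{Delta}), $\Delta_l-\Delta_0=-t\,(Y_l-Y_0)$. The functions
$\Delta_0+\lambda(\Delta_l-\Delta_0)$, $0\le\lambda\le1$, have a unique critical point
$\chi_\lambda$ in $\D_{1/2}$. The derivative of the critical value with respect to
$\lambda$ is $(\Delta_l-\Delta_0)(\chi_\lambda)$. Hence $-d_l/t$ is an average of values
of $Y_l-Y_0$, and it satisfies (\ref{three}) as well.

The bounds on $|d_l|$ follow, since $(|b|/5)^m\le|P|\le|b|^m$. Finally, up to four
factors $\simeq1$ or their inverses,
$$
  \frac{d_2^2}{d_1d_3}\quad\text{equals}\quad\frac{a^3}{4\sqrt2},
$$
which is purely imaginary by (\ref{a}).
\end{proof}

\section{Walls in the parameter space}\label{walls sec}

We will now show that connectivity of $J$ forces the fold values to be nearly
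real, both on the unit scale and on very small scales. Combined with the tilt,
this gives hypersurfaces that $\MM$ cannot cross.

\begin{lem}\label{detect}
Let $(c_n,b_n)\to(-2,0)$ with $b_n\ne0$, and let $(f_n,g_n)\colon\D\to W^u(\beta)$
be holomorphic immersions. Assume that the $g_n$ are uniformly bounded, and that
the $f_n$ converge locally uniformly to a non-constant function $f$ which has a
non-real critical value. Then $(c_n,b_n)\notin\MM$ for large $n$.
\end{lem}

\begin{proof}
Let $f'(\tau_0)=0$ and $f(\tau_0)\notin\R$. By (\ref{green}), near $\tau_0$ the
functions $G^+(f_n,g_n)$ are positive and harmonic, and they converge to $G\circ f$.
The holomorphic function $\partial(G\circ f)/\partial\tau$ has an isolated zero at
$\tau_0$. By Hurwitz's Theorem, $G^+(f_n,g_n)$ has a critical point near $\tau_0$.
Apply Theorem~\ref{criterion}(1).
\end{proof}

In the next two lemmas, $n$ goes to infinity along an arbitrary subsequence, and
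$(s_n,t_n)\in\MM^n$ with $t_n\ne0$.

\begin{lem}\label{unit scale}
$\Im\Th^\pm(s_n,t_n)\to0$.
\end{lem}

\begin{proof}
Otherwise we may assume that $\Th^\si(s_n,t_n)\to\Th\notin\R$ for some $\si$. Apply
$F^{n+1}$ to an unstable disk of class $\si$. By Lemma~\ref{passage} and
(\ref{first step}),
$$
  x_{n+1}(\chi)\to2\cos\sqrt{\Th+\chi^2},
$$
while $x_n(\chi)$ stays bounded. The limit has the critical value $2\cos\sqrt\Th$.
It is not real, since $\Th$ is a non-real number close to $\pi^2/4$. This
contradicts Lemma~\ref{detect}.
\end{proof}

\begin{lem}\label{small scale}
Fix $\si$, $l$ and a marked number $A$, and let $\zeta$ be the value of
$\zeta_l^\si(A)$ at $(s_n,t_n)$. If $\zeta\to0$ and $|\zeta|\ge\exp(-n^4)$, then
$\dist(\arg\zeta,\pi\Z)\to0$.
\end{lem}

\begin{proof}
Assume that $\dist(\arg\zeta,\pi\Z)\ge\gamma>0$ along a subsequence. By
(\ref{Delta}), near $0$ we can write $\Delta_l=\zeta+\phi^2$, where $\phi$ is
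univalent and converges to the identity. Since $\zeta\to0$, the equation
$\phi(\chi)=\sqrt\zeta\,\tau$ defines a univalent function $\chi(\tau)$ on $\D$, and
$$
  \Delta_l(\chi(\tau))=\zeta\,(1+\tau^2).
$$
Let $(x_j)$ be the orbit of the point of the unstable disk with coordinate
$\chi(\tau)$. Let $(\bar x_j)$ be the orbit from Lemma~\ref{stable} with the same
$\chi$. Their difference $\de_j=x_j-\bar x_j$ satisfies
$$
  \de_0=0,\qquad\de_1=4^{-n}\zeta\,(1+\tau^2)\ne0 .
$$

We magnify this difference to a small but definite size $\kappa>0$, to be chosen in
terms of $\gamma$ and $A$. Write $x_j^*=x_j^*(A)$, and consider the real numbers
$$
  \La_j=\prod_{i=1}^{j-1}2x_i^* .
$$
All the factors are bounded away from $0$, and all but at most $k$ of them have
modulus at least $2$. Hence
\begin{equation}\label{geometric}
  \sum_{i\le j}|\La_i|\le C\,|\La_j| .
\end{equation}
Furthermore, $\La_{n+1+k}=O(4^n)$, and from this moment on $|\La_j|$ doubles at each
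step. So there is a moment $N>n+1+k$, with $N=O(n^4)$, for which
$$
  w=4^{-n}\La_N\,\zeta\quad\text{satisfies}\quad\kappa/4\le|w|<\kappa/2 .
$$

By (\ref{difference}), the ratios $q_j=\de_{j+1}/\de_j$ satisfy $q_1=S_1$ and
$q_j=S_j-b/q_{j-1}$, where
$$
  S_j=2\bar x_j+\de_j=2x_j^*+\de_j+O(2^{-n}).
$$
As long as the $\de_j$ stay small, the $q_j$ stay away from $0$, and
$$
  \de_j=\La_j\,\de_1\prod_{i<j}\big(1+O(|\de_i|+2^{-n})\big).
$$
We have $|\La_N\de_1|\le\kappa$ and $N2^{-n}\to0$. If $\kappa$ is small, then
(\ref{geometric}) shows by induction that, for all $j\le N$, the last product is
$1+O(\kappa)+o(1)$. Therefore
$$
  x_N(\tau)=-1+w\,(1+\tau^2)\big(1+O(\kappa)\big)+o(1),
$$
and $x_{N-1}(\tau)$ is bounded.

Passing to a subsequence, we may assume that $w\to w_\infty$ and that $x_N$ converges
locally uniformly on $\D$ to
$$
  f(\tau)=-1+w_\infty(1+\tau^2)(1+e(\tau)),\qquad|e|\le C\kappa ,
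$$
where $C$ is independent of $\kappa$. By Cauchy's estimate and Rouch\'e's Theorem,
$f$ has a critical point $\tau_0=O(\kappa)$. Its critical value is
$-1+w_\infty(1+O(\kappa))$. Since $\La_N$ is real,
$\dist(\arg w_\infty,\pi\Z)\ge\gamma$. So this value is not real if $\kappa$ is
small enough, which contradicts Lemma~\ref{detect}.
\end{proof}

\begin{thm}[Walls]\label{walls}
Fix a class $\si$ and a marked number $A$. For all large $n$,
$$
  \Re\zeta_0^\si(A)\ne0\qquad\text{on}\quad\MM^n\cap\{|b|\ge32^{-n}\}.
$$
\end{thm}

\begin{proof}
Assume that there is a sequence of parameters in these sets with $\Re\zeta_0=0$. By
Lemma~\ref{unit scale} and (\ref{zeta}), we have $\Im\zeta_0\to0$, and hence
$\zeta_0\to0$. Since $\zeta_0$ is purely imaginary, Lemma~\ref{small scale} implies
that $|\zeta_0|<\exp(-n^4)$ for large $n$.

By Proposition~\ref{tilt}, this is negligible compared with the displacements.
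Thus, $\zeta_l=d_l\,(1+o(1))$ for $l=1,2,3$. In particular, $\zeta_l\to0$ and
$|\zeta_l|\ge\exp(-n^4)$. Applying Lemma~\ref{small scale} to these three fold
values, we see that the arguments of $d_1$, $d_2$, $d_3$ approach $\pi\Z$. Then so
does the argument of $d_2^2/(d_1d_3)$, contradicting Proposition~\ref{tilt}.
\end{proof}

\section{Connected Julia sets}\label{connected sec}

Here we construct parameters in $\MM^n$. The tilt is now used in the opposite
regime: the displacements within a class will be too small to matter, and only the
two classes have to be controlled.

\subsection{A sufficient condition}

\begin{lem}\label{cones}
Let $b\ne0$. Assume that every orbit with $|x_0|\le2|b|$ and $|x_{-2}|\le3$ is
bounded in the future. Then $J$ is connected.
\end{lem}

\begin{proof}
Let $(x_j)$ be an escaping orbit which is bounded in the past, and let
$(u_j,u_{j-1})$ be the iterates of a vector $e\ne0$ such that $u_j\to0$ as
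$j\to-\infty$. By Theorem~\ref{criterion}(2), it is enough to show that
$\partial G^+(e)\ne0$.

By (\ref{filtration}) and the assumption, $|x_j|>2|b|$ for all $j$. If
$|x_{j-1}|\le1$, then $|x_j|\ge|c|-1-3|b|\ge1/2$. It follows that
$|x_jx_{j-1}|>|b|$ for all $j$. Since $u_{j+1}=2x_ju_j-bu_{j-1}$, the cone
condition
\begin{equation}\label{cone}
  |u_{j+1}|\ge|x_j|\,|u_j|
\end{equation}
passes from time $j-1$ to time $j$. If it fails at time $j$, then $u_j\neq0$ and
$$
  |u_{j-1}|>|x_j|\,|u_j|/|b|>2|u_j| .
$$
As $u_j\to0$ in the past, this cannot happen for all $j\le0$. So (\ref{cone}) holds
for all $j\ge0$, and $u_j\ne0$ for $j\ge1$.

Now, $2\,\partial G^+(e)=\lim2^{-j}u_j/x_j$. The ratio of two consecutive terms of
this sequence is
$$
  \Big(1-\frac{b\,u_{j-1}}{2x_ju_j}\Big)\frac{x_j^2}{x_{j+1}}=1+O(1/|x_j|),
  \qquad j\to+\infty .
$$
The errors are summable, so the limit is not zero.
\end{proof}

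\subsection{The trap}
Let $(x_j^\pm)$ be the two orbits with $x_0^\pm=0$ and $x_{-1}^\pm=\pm\sqrt{-c}$. By
Lemma~\ref{passage},
\begin{equation}\label{model orbits}
  x_j^\pm=x_j^*(\Th^\pm)+O(2^{-n}),\qquad1\le j\le n+1+k,
\end{equation}
for any fixed $k$. The constants $C$, $C_1$ below are absolute.

\begin{lem}\label{shadow}
If an orbit satisfies $|x_1-x_1^\si|+|b\,x_0|\le\eta\le8^{-n}$, then
$|x_j-x_j^\si|\le C4^n\eta$ for $1\le j\le n+1$.
\end{lem}

\begin{proof}
Let $\de_j=x_j-x_j^\si$. By (\ref{difference}), we have $|\de_2|\le5\eta$, and
$$
  |\de_{j+1}|\le(|S_j|+|b|)\max(|\de_j|,|\de_{j-1}|),\qquad j\geq2 .
$$
As long as $|\de_j|\le2^{-n/2}$, formula (\ref{model orbits}) gives
$|S_j|+|b|\le4\big(1+O(4^{j-n}+2^{-n/2})\big)$. The product of these factors over
$j\le n$ is $O(4^n)$. Since $4^n\eta\le2^{-n}$, the induction closes.
\end{proof}

Let $|b|\le r\le4^{-n}$, and consider an orbit with $|x_0|\le r$ and
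$|x_{-2}|\le3$. Since $x_{-1}^2=-c+x_0+bx_{-2}$, we have
$x_{-1}=\si\sqrt{-c}+O(r)$ for one of the signs $\si$, which we call the class of
the orbit. Then $x_1-x_1^\si=O(r^2)$, and Lemma~\ref{shadow} yields
\begin{equation}\label{return}
  |x_j-x_j^\si|\le C_14^nr^2,\qquad1\le j\le n+1 .
\end{equation}
Let $\rho=\min\{1,1/(2C_1)\}$. We say that an orbit is {\it trapped} at time $j$ if
$$
  |x_j|\le\rho\,4^{-n},\qquad\Re x_{j-1}>0,\qquad|x_{j-2}|\le3 .
$$

\begin{lem}\label{trap}
Assume that
\begin{equation}\label{plus}
  0<|t|<\rho/2\qquad\text{and}\qquad|x_{n+1}^+|<\rho\,4^{-n}/2 .
\end{equation}
If every orbit of class $-$ with $|x_0|\le2|b|$ and $|x_{-2}|\le3$ is trapped at
some time, then $J$ is connected.
\end{lem}

\begin{proof}
Let an orbit be trapped at time $0$. Then it has class $+$. By (\ref{return}) with
$r=\rho4^{-n}$, we have $|x_{n+1}|\le\rho4^{-n}$. By (\ref{model orbits}), $x_n$ is
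close to $\sqrt2$, and $|x_j|\le3$ for $1\le j\le n$. So the orbit is trapped again
at time $n+1$. By induction, it is bounded in the future.

An orbit of class $+$ with $|x_0|\le2|b|$ and $|x_{-2}|\le3$ is trapped at time $0$.
Hence Lemma~\ref{cones} applies.
\end{proof}

\subsection{Two ways into the trap}
If the Jacobian is very small, both classes can take the same route.

\begin{prop}\label{same route}
There is $\rho_1>0$ with the following property. For all large $n$ and every $b$
with $0<|b|\le\rho_116^{-n}$, there is $s=s_0+o(1)$ such that $(s,4^nb)\in\MM^n$.
\end{prop}

\begin{proof}
Here $t=4^nb=o(1)$. By (\ref{model orbits}), as a function of $s$, the point
$x^+_{n+1}$ converges to $2\cos\sqrt{2s/3}$. This function has a simple zero at
$s_0$. So we can choose $s=s_0+o(1)$ with $x^+_{n+1}=0$, and (\ref{plus}) holds.

An orbit of class $-$ with $|x_0|\le2|b|$ and $|x_{-2}|\le3$ has
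$x_1-x_1^+=O(|b|)$. By Lemma~\ref{shadow}, it follows the orbit $(x_j^+)$, and
$x_{n+1}=O(4^n|b|)$. So it is trapped at time $n+1$ if $\rho_1$ is small enough.
Apply Lemma~\ref{trap}.
\end{proof}

For Jacobians of order $4^{-n}$, we let the class $-$ make a detour. Given $k\ge3$,
let
$$
  \theta=\frac\pi2+\frac{\pi}{2^{k+1}},\qquad\xi=2\cos\theta .
$$
Then
\begin{equation}\label{detour}
  T^{k-1}(\xi)=\sqrt2,\qquad T^k(\xi)=0,\qquad0<|(T^k)'(\xi)|\le2^{k+1}.
\end{equation}
Let $(s_*,t_*)$ be the real point with coordinates $\Th_*^+=\pi^2/4$ and
$\Th_*^-=\theta^2$. It is within $O(2^{-k})$ of the center of $\PP$, and $t_*>0$.

\begin{prop}\label{two routes}
If $k$ is large enough, then for all large $n$ the interior of $\MM^n$ contains a
real point $(s_n,t_n)$, and $(s_n,t_n)\to(s_*,t_*)$.
\end{prop}

\begin{proof}
By (\ref{model orbits}), the holomorphic maps
$(s,t)\mapsto(x^+_{n+1},\,x^-_{n+1+k})$ converge uniformly to
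$$
  \big(2\cos\sqrt{\Th^+},\ T^k(2\cos\sqrt{\Th^-})\big).
$$
By (\ref{detour}), the limit has a non-degenerate zero at $(s_*,t_*)$. So our maps
have a unique zero $(s_n,t_n)$ nearby, and it is real by symmetry. Take $k$ so large
that $t_*<\rho/4$. In a small neighborhood of $(s_n,t_n)$, we then have (\ref{plus}),
as well as
$$
  |t|<2t_*\qquad\text{and}\qquad|x^-_{n+1+k}|<\rho\,4^{-n}/2 .
$$

For such a parameter, take an orbit of class $-$ with $|x_0|\le2|b|$ and
$|x_{-2}|\le3$, and let $\de_j=x_j-x_j^-$. By (\ref{return}) with $r=2|b|$,
$$
  |\de_n|,\ |\de_{n+1}|\le4C_1|t|^2\,4^{-n}.
$$
Since $k$ is fixed as $n\to\infty$, equation (\ref{difference}) gives
$$
  \de_{n+1+k}=\big((T^k)'(\xi)+o(1)\big)\,\de_{n+1}+o(1)\,\de_n .
$$
As $|t|=O(2^{-k})$, we conclude that $|\de_{n+1+k}|\le C2^{-k}4^{-n}$ for large $n$,
with $C$ independent of $k$. Choose $k$ so that $C2^{-k}\le\rho/2$. Then
$|x_{n+1+k}|\le\rho4^{-n}$. The two preceding terms are close to $\sqrt2$ and to
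$T^{k-2}(\xi)\in[-2,2]$. So the orbit is trapped at time $n+1+k$, and
Lemma~\ref{trap} applies.
\end{proof}

\section{Islands of the connectedness locus}

It remains to surround the parameters of \S\ref{connected sec} with the walls of
\S\ref{walls sec}. We call a non-empty subset of a space an {\it island} if it is
compact and relatively open. An island is a union of connected components.

Given marked numbers $L<R$ and a height $H>0$, let
$$
  \NN_n^\si(L,R,H)=\big\{(s,t)\in\PP:\ \
  \Re\zeta_0^\si(L)\ge0\ge\Re\zeta_0^\si(R),\ \ |\Im\Th^\si|\le H\big\}.
$$
This set is closed in $\PP$. By (\ref{zeta}), it lies between the two sets
\begin{equation}\label{rectangle}
  \big\{L\pm C2^{-n}\le\Re\Th^\si\le R\mp C2^{-n},\ \ |\Im\Th^\si|\le H\big\}.
\end{equation}
Theorem~\ref{walls} and Lemma~\ref{unit scale} imply:

\begin{lem}\label{strict}
For all large $n$, the three inequalities that define $\NN_n^\si(L,R,H)$ are strict
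at every point of $\MM^n\cap\NN_n^\si(L,R,H)$ with $|b|\ge32^{-n}$. \qed
\end{lem}

\begin{thm}[Islands]\label{islands}
The connectedness locus $\MM$ has a sequence of pairwise disjoint islands that
converge to $(-2,0)$. Each of them is disjoint from the line $b=0$ and contains a
ball of $\C^2$ centered at a real parameter. In particular, $\MM$ and $\MM\cap\R^2$
have infinitely many connected components and are not locally connected at
$(-2,0)$.
\end{thm}

\begin{proof}
Fix $k$ and $(s_*,t_*)$ as in Proposition~\ref{two routes}. Choose marked numbers
$$
  L^+<\Th_*^+<R^+<L^-<\Th_*^-<R^-
$$
so close to $\Th_*^\pm$, and $H>0$ so small, that the compact set
$$
  Q=\{L^\si\le\Re\Th^\si\le R^\si,\ \ |\Im\Th^\si|\le H\ \text{ for }\si=\pm\}
$$
is contained in $\PP$. On $Q$ we have $2\sqrt2\,|t|\ge L^--R^+>0$.

Let
$$
  \NN_n=\NN_n^+(L^+,R^+,H)\cap\NN_n^-(L^-,R^-,H).
$$
By (\ref{rectangle}), this set lies in an $O(2^{-n})$-neighborhood of $Q$. So it is
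compact, and $|t|$ is bounded away from $0$ on it, uniformly in $n$. In particular,
$|b|>32^{-n}$ on $\NN_n$. By Lemma~\ref{strict}, the set $\MM^n\cap\NN_n$ lies in
the interior of $\NN_n$. Hence it is both open and closed in $\MM$, in the original
parameters. It is compact, since having a disconnected Julia set is an open
condition for $0<|b|<1$ \cite{BS}. By Proposition~\ref{two routes}, it contains a
ball centered at the real point $(s_n,t_n)$.

On this island, $|c+2-4^{-n}s_0|<\eps4^{-n}$ and $0<|b|<\eps4^{-n}$. So the islands
are pairwise disjoint and converge to the point $(-2,0)\in\MM$. Any neighborhood of
this point in $\MM$, or in $\MM\cap\R^2$, properly contains the trace of an island,
and hence is disconnected.
\end{proof}

\begin{thm}[Slices]\label{slices}
For every sufficiently small $b\in\C\smallsetminus\{0\}$, the slice $\MM_b$ has at
least $\frac1{20}\log(1/|b|)$ connected components.
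\end{thm}

\begin{proof}
Choose marked numbers $L<\pi^2/4<R$ within $\eps/4$ of $\pi^2/4$, and let
$H=\eps/4$. Consider any $n$ such that
\begin{equation}\label{range}
  32^{-n}\le|b|\le\rho_116^{-n}.
\end{equation}
If $b$ is small, then $n$ is large and $t=4^nb$ is small. By (\ref{rectangle}), the
set of those $s$ for which $(s,t)\in\NN_n^+(L,R,H)$ is a compact subset of the disk
$|s-s_0|<\eps$. By Lemma~\ref{strict}, it cuts out an open and closed subset of
$\MM_b$. By Proposition~\ref{same route}, this subset is not empty.

The subsets obtained for different $n$ are disjoint. The number of integers $n$ that
satisfy (\ref{range}) is
$$
  \frac{\log(1/|b|)}{20\log2}+O(1),
$$
and the conclusion follows since $\log2<1$.
\end{proof}

\section{Open Problems}

Our arguments are confined to a neighborhood of the Chebyshev parameter, where the
limiting Julia set is straight. They suggest the following questions.

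\begin{enumerate}
\item Do islands of $\MM$ accumulate at every boundary point of the Mandelbrot set?
\item Does $\MM_b$ have infinitely many components for every small $b\ne0$?
\item Can a dissipative H\'enon diffeomorphism with connected Julia set have a
homoclinic tangency?
\item Describe the component of $\MM$ that contains the Mandelbrot set.
\end{enumerate}

\section{List of special notations}

\begin{itemize}
\item[] $A$, $L$, $R$ \ marked numbers, \S3.4
\item[] $a$ \ the imaginary point in the past, \S3.3
\item[] $\beta$ \ the fixed point near $2$, \S2
\item[] $d_l$ \ displacements of the fold values, \S4
\item[] $\Delta_l$, $\zeta_l^\si(A)$ \ the fold and its critical value, \S3.4
\item[] $m=n^2$ \ length of the common part of the four pasts, \S3.3
\item[] $\MM$, $\MM_b$, $\MM^n$ \ connectedness locus, its slice and its rescaling,
\S\S1, 2
\item[] $\PP$ \ bidisk of rescaled parameters $(s,t)$, \S2
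\item[] $\Th^\pm$ \ linear coordinates on $\PP$, \S2
\item[] $x_j^*(\Th)$ \ model sequence, \S3.1
\item[] $Y_l^\si$ \ unstable disk of class $\si$ with past $l$, \S3.3
\end{itemize}

\end{document}
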